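# First-order convergence through singularities for mean curvature flow, with and without Dirichlet boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove error estimates for a time discretization of mean curvature flow without assuming that the exact surface stays smooth. The method is diffusion and thresholding, with local time steps near a fixed boundary. For $C^{1,1}$ periodic data, the error in the level set function is at most $C\tau|\log\tau|^9$ up to time $1/\tau$, in every dimension and through arbitrary singularities. The same order holds on bounded time intervals for surfaces whose fixed boundary is a graph over the boundary of a strictly mean convex domain. Up to the logarithm this is the order known for smooth flows, and it cannot be improved. The proof rests on a non-collapsing estimate, which bounds the inscribed and exscribed radii from below by the solution of a linear equation on the surface.

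**Keywords.** mean curvature flow · surfaces with boundary · singularities · thresholding · non-collapsing · error estimates

## 1 Introduction

A surface moving by mean curvature can become singular in finite time, whether or not its boundary is held fixed. The level set formulation [7, 14, 23] continues the motion past singularities. This article asks how accurately that continuation can be computed.

For parametric methods, the first error estimates for closed surfaces are due to Kovács, Li and Lubich [18]. Ivaniszyn, Morin and Pauletti [17] obtained optimal estimates for surfaces with a fixed boundary, and their work is our starting point. These results, like the more recent [9, 20], assume that the exact surface is smooth on the whole time interval.

The thresholding scheme of Merriman, Bence and Osher [22] passes through singularities. Evans [12] and Barles and Georgelin [5] proved its convergence without a rate, and Krämer and Laux [19] added obstacles. Ishii [16] proved first order in the time step $\tau$ for smooth flows, and showed on the shrinking circle that this order is optimal.

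The published rates past general singularities are lower. Deckelnick [8] obtained a small algebraic rate for a finite difference scheme. For the Allen–Cahn equation, Alfaro, Droniou and Matano [1] located the interface up to its thickness times a logarithm. The corresponding thickness for thresholding is $\sqrt\tau$, and for Lipschitz data no better order is possible (Example 1).

We show that, for smooth initial data, singularities cost only a logarithm:
$$\|u_k-u(\cdot,k\tau)\|_{L^\infty}\le C\tau|\log\tau|^9. \tag{1.1}$$
Here $u$ is the level set function and $u_k$ its approximation. Nothing is assumed about convexity, the type of the singularities, or fattening. To our knowledge, this is the first estimate of first order for thresholding through general singularities. It concerns a different method from that of [17] and says nothing about parametric schemes.

Section 2 states the problem. Section 3 studies a smooth auxiliary surface, and Section 4 contains comparison results for the heat equation. Section 5 defines the scheme and proves (1.1). Section 6 discusses implementation and examples.

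**Main challenges.**

- *Unbounded curvature.* The local velocity error has size $\tau|A|^3$, with $A$ the second fundamental form. A parallel surface at distance $\sigma$ gains only $\sigma|A|^2$. First order therefore requires an offset that varies from about $\tau$ on regular parts to about $\sqrt\tau$ near singularities.
- *Variation of the offset.* A variable offset produces gradient terms, which must be absorbed even where $\sigma|A|$ is large.
- *Nearby flat sheets.* Where $A=0$ there is no gain at all. A Taylor remainder would accumulate there, so consistency must be proved without one.
- *The boundary.* A diffusion step reaches a distance $\sqrt\tau$, but the boundary has to be located to order $\tau$.

**Main contributions.**

- Proposition 3.4 gives the non-collapsing estimate. It builds on the two-point method of Andrews [2, 3] and on Brendle's gradient term [6].
- Lemma 4.3 gives a pointwise criterion for consistency with an offset far below $\sqrt\tau$.
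- Proposition 5.4 shows that a union of balls of variable radius is a barrier for the scheme.
- Theorem 5.5 is the main result, and Corollary 5.6 translates it to individual surfaces.

### 1.1 Notation for evolving surfaces

An evolving hypersurface has position $X$, outer unit normal $\nu$ and principal curvatures $\lambda_i$, so that $\nabla_i\nu=\lambda_ie_i$ in a principal frame. We write $f_i=\nabla_if$ and $\square=\partial_t-\Delta$, with $\partial_t$ taken along normal trajectories. Under mean curvature flow [15],
$$\square X=0,\qquad \square\nu=|A|^2\nu,\qquad \square A=|A|^2A, \tag{1.2}$$
where $A$ is viewed as the Weingarten map.

### 1.2 Discrete setting

Throughout, $\tau$ is sufficiently small and
$$L=\log(1/\tau),\qquad \eta=1/L,\qquad \alpha=L^{-3},\qquad \delta=7\sqrt{\tau L}.$$
We write $a\ll b$ if $a/b\to0$ uniformly as $\tau\to0$. The vector $Z$ is standard Gaussian, and $\Phi$ is the standard normal distribution function.

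Let $\mathcal Mf(x)$ be the largest median of $f(x+\sqrt{2\tau}Z)$. Then
$$\{\mathcal Mf\ge\lambda\}=\{e^{\tau\Delta}1_{\{f\ge\lambda\}}\ge\tfrac12\}.$$
Thus $\mathcal M$ performs one thresholding step on each superlevel set separately; see [11].

## 2 Mean curvature flow past singularities

### 2.1 Weak formulation

We treat two cases together.

**(P)** Here $\Omega=\mathbb R^d$ with $d\ge2$, and $T\le1/\tau$. The function $u_0$ is periodic, $|\nabla u_0|\le1$, and $\nabla u_0$ is 1-Lipschitz. Closed surfaces are included by taking a large period cell.

**(D)** Here $d\ge3$, $T$ is fixed and $\Omega=D\times\mathbb R$. The domain $D\subset\mathbb R^{d-1}$ is smooth and bounded, and $\partial D$ has positive mean curvature. The function $u_0\in C^\infty(\overline\Omega)$ equals $x_d-\varphi(x')$ on $\partial\Omega$, where $x=(x',x_d)$. Moreover, $u_0-x_d$ is periodic in $x_d$, and the level sets of $u_0$ have uniformly bounded area.

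Case (D) covers every smooth compact embedded hypersurface in $\overline\Omega$ that meets $\partial\Omega$ transversally, exactly along its boundary $\Gamma=\operatorname{graph}\varphi|_{\partial D}$. Indeed, one takes a defining function with the required boundary values that equals $x_d-\varphi$ for large $|x_d|$, makes it Morse, and continues $u_0-x_d$ periodically. The surface need not be a graph, and its mean curvature need not vanish on $\Gamma$.

**Problem 2.1.** Find the continuous viscosity solution, with the periodicity of the data, of
$$u_t=|\nabla u|\operatorname{div}\frac{\nabla u}{|\nabla u|}\quad\text{in }\Omega\times(0,T],\qquad u=u_0\quad\text{at }t=0\text{ and on }\partial\Omega.$$

Constants $C$, $c$ and the smallness of $\tau$ depend only on $d$ in case (P), and on $\Omega$, $u_0$, $T$ in case (D). We write $\rho$ for the signed distance to $\partial\Omega$, positive inside, with $\rho=\infty$ in case (P). In case (P) we may assume that $u_0$ is smooth, because the flow and $\mathcal M$ are contractions in the maximum norm.

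### 2.2 Regularization

For $0<\varepsilon\le1$ let $u^\varepsilon$ solve, with the same data,
$$u^\varepsilon_t=\Delta u^\varepsilon-\frac{D^2u^\varepsilon(\nabla u^\varepsilon,\nabla u^\varepsilon)}{W^2},\qquad W=\sqrt{\varepsilon^2+|\nabla u^\varepsilon|^2}.$$
We use the standard properties of this approximation [10, 14, 23]. The solution exists for all times, is smooth up to the boundary for $t>0$, and converges uniformly to $u$ on $[0,T]$ as $\varepsilon\to0$. Uniformly in $\varepsilon$,
$$|u^\varepsilon_t|+|\nabla u^\varepsilon|\le C,\qquad |u^\varepsilon-u_0|\le C\rho. \tag{2.1}$$
These bounds follow from the maximum principle. In case (D) the barriers near $\partial\Omega$ are $u_0\pm C\rho$, since $\Delta\rho<0$ there.

## 3 Surface approximation

### 3.1 The auxiliary surface

The graph $M_t=\{\varepsilon x_{d+1}=u^\varepsilon(x,t)\}\subset\mathbb R^{d+1}$ moves by mean curvature and bounds $F_t=\{\varepsilon x_{d+1}\le u^\varepsilon\}$. In case (D) we control it near the boundary by the following results.

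**Theorem 3.1** (White [24, 25]). *Consider embedded mean curvature flows of hypersurfaces, smooth up to the boundary for $t>0$. Suppose that their areas are locally uniformly bounded and that their fixed boundaries converge smoothly to $\Gamma_\infty$.*

1. *A subsequence converges to a standard Brakke flow with boundary $\Gamma_\infty$.*
2. *If a tangent flow of the limit at a point of $\Gamma_\infty$, at a positive time, lies in a wedge of angle less than $\pi$ whose edge is the tangent space of $\Gamma_\infty$, then it is a static half-hyperplane of multiplicity one.*
3. *The convergence is smooth near such a point. It is also smooth near interior points where a tangent flow is a hyperplane of multiplicity one.*

**Lemma 3.2.** *In case (D) there is $r>0$, independent of $\varepsilon$, such that $M_t\cap\{\rho\le2r\}$ is a graph $x_d=h(x',x_{d+1},t)$ with $|\nabla h|+|D^2h|+|h_t|\le C$.*

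*Proof.* On $\partial\Omega$ we have $\partial_du^\varepsilon=1$, so $\partial_du^\varepsilon/W\ge c_1>0$ there. We claim that $\partial_du^\varepsilon/W\ge c_1/2$ on $\{\rho\le4r\}$ for some $r$. Otherwise this fails at points $(X_j,t_j)$ of flows $M^j$ with $\rho(X_j)\to0$. After translations in $x_d$ and $x_{d+1}$, we may assume that the points and the boundaries converge.

By the coarea formula, the initial area in each slab of unit height is bounded. For $\phi=e^{-|x_{d+1}|}$ we have $\frac d{dt}\int\phi\le\int|\nabla\phi|^2/(4\phi)\le\frac14\int\phi$. Hence Theorem 3.1 applies.

If $\lim t_j>0$, then (2.1) confines the tangent flows at the limit point to a wedge. The convergence is smooth there, which contradicts the bound on $\partial\Omega$.

If $t_j\to0$, rescale parabolically by $t_j^{-1/2}$ about $X_j$. The initial surfaces converge smoothly to a hyperplane or a half-hyperplane. Since $|u^\varepsilon-u_0|\le Ct$, the limit flow stays in it, with multiplicity at most one. By part 3 the normals at $(X_j,t_j)$ converge to the initial normal, again a contradiction.

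The claim gives a uniformly Lipschitz graph $h$. It solves a uniformly parabolic equation with smooth initial values and time-independent boundary values. We now use the local estimates of [21], on successively smaller collars. First, $h$ is bounded in $C^{1+\gamma,(1+\gamma)/2}$ and locally in $W^{2,1}_q$ for every $q<\infty$. Its time difference quotients solve a linear equation with zero boundary values and bounded initial values, so $h_t$ is bounded. Its derivatives tangential to the boundary solve linear equations with right-hand sides in $L^q$, so their gradients are bounded. The equation then bounds the remaining second derivative. ∎

In case (D) we extend $h$ across $\partial D$, smoothly for $t>0$ and with the same bounds. We make it equal to $\varepsilon x_{d+1}$ far from $D$. Then $M_t$ is complete and bounds an extended set $F_t$. We call $\{\rho\le r\}$ the *wall zone*; it is empty in case (P). Outside the wall zone, periodicity makes the maximum principle applicable.

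### 3.2 Non-collapsing

Fix a constant $\mu_0\ge1$ and define
$$\mu^\pm(p,t)=\max\Big\{\mu_0,\ \sup_{q\ne p}\frac{\pm2\,(X(p)-X(q))\cdot\nu(p)}{|X(p)-X(q)|^2}\Big\}.$$
The quotient extends continuously to $q=p$ in each direction $e$, with value $\pm A(e,e)$. Hence $\mu^\pm$ is continuous and $\mu^\pm\ge\pm\lambda_i$.

In case (P) take $\mu_0=1$. In case (D), Lemma 3.2 lets us take $\mu_0\ge4/r$ so large that $\mu^\pm=\mu_0$ in the wall zone. Taylor's formula for $u_0$ gives $\mu^\pm\le C/W$ at $t=0$.

Let $s>0$ solve
$$\square s=-|A|^2s\quad\text{on }M_t\cap(\Omega\times\mathbb R),\qquad s=c_0W(\cdot,0)\quad\text{on the parabolic boundary}. \tag{3.1}$$
We choose the constant $c_0$ so small that $\mu^++\mu^-\le1/s$ at $t=0$ and $s\le1/(4\mu_0)$ at all times.

In case (D), Lemma 3.2 and linear parabolic theory show that in the wall zone
$$s\ge c,\qquad|\nabla s|\le C,\qquad s\text{ and }\nu\text{ are uniformly }\tfrac12\text{-Hölder in time}. \tag{3.2}$$
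We extend $s$ across the boundary, keeping (3.2) and $s\le1/(2\mu_0)$.

The next computation is Brendle's [6]. We include it, with the degenerate cases, because no convexity is available here.

**Lemma 3.3.** *Let $(p,t)$ lie outside the wall zone, with $t>0$. For either sign there are a smooth function $a\le\mu^\pm$ near $(p,t)$ and numbers $\omega_i$ such that, at $(p,t)$,*
$$a=\mu^\pm,\qquad a_i=(a\mp\lambda_i)\omega_i,\qquad \square a\le|A|^2a-2\sum_i(a\mp\lambda_i)\omega_i^2.$$

*Proof.* By reversing $\nu$ it suffices to treat $\mu^+$. If $\mu^+=\mu_0$, take $a\equiv\mu_0$ and $\omega_i=0$.

Suppose next that $\mu^+>\mu_0$ is attained at some $q\ne p$. Then $|X(p)-X(q)|<2/\mu_0$, so $X(q)\in\Omega\times\mathbb R$. Write $X(p)-X(q)=lw$ with $|w|=1$, and put $w_i=w\cdot e_i$. A sphere touches $M_t$ at $p$ and $q$, so the vectors $e_i-2w_iw$ form an orthonormal frame at $q$.

Identify normal coordinates at $p$ and $q$ through these frames, and let $V$ be the difference of the corresponding positions. At $(p,t)$ we have $\square V=0$ and $\nabla_iV=2w_iw$. Define $a$ by $\frac12a|V|^2=V\cdot\nu$. One derivative gives $a_i=-2(a-\lambda_i)w_i/l$. Applying $\square$ gives
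$$\tfrac12l^2\square a-4a\sum_i w_i^2+8\sum_i(a-\lambda_i)w_i^2=\tfrac12l^2|A|^2a-4\sum_i\lambda_iw_i^2.$$
This is the assertion with $\omega_i=-2w_i/l$.

In the remaining case $\mu^+=\lambda_1$ is the largest principal curvature. Along the geodesic with unit direction $e$, the quotient at distance $l$ is $A(e,e)+\frac l3\nabla A(e,e,e)+O(l^2)$. Hence the symmetric tensor $\nabla A$ vanishes on the top eigenspace.

Put $\omega_i=\nabla_iA_{11}/(\lambda_1-\lambda_i)$ if $\lambda_i<\lambda_1$, and $\omega_i=0$ otherwise. Take $a=A(V,V)/|V|^2$, where $V=e_1$, $\nabla_1V=\sum_i\omega_ie_i$ and $\nabla_kV=0$ for $k>1$ at $(p,t)$. Then $a_i=\nabla_iA_{11}$, and (1.2) gives
$$\square a=|A|^2a-4\sum_i\omega_i\nabla_1A_{1i}+2\sum_i(a-\lambda_i)\omega_i^2.$$
The Codazzi equations finish the proof. ∎

The key observation is that the principal curvatures cancel when the two gradient terms are combined.

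**Proposition 3.4.** *We have $\mu^++\mu^-\le1/s$ and $\mu^\pm\le C/W$. In particular, the open ball $B(X-s\nu,s)$ lies in $F_t$, the open ball $B(X+s\nu,s)$ misses $F_t$, and*
$$s|\lambda_i|\le1,\qquad(s+\varepsilon)|A|\le C. \tag{3.3}$$

*Proof.* For $\gamma>0$, the function $g=(1+\gamma)e^{\gamma t}/s$ satisfies
$$\square g=|A|^2g-2|\nabla g|^2/g+\gamma g.$$
Suppose that $\mu^++\mu^-$ reaches $g$ for a first time. This happens outside the wall zone and at $t>0$. Let $(a,\omega_i)$ and $(\tilde a,\tilde\omega_i)$ be given by Lemma 3.3 for the two signs. At that point $g=a+\tilde a$, $\nabla g=\nabla(a+\tilde a)$ and $\square g\le\square(a+\tilde a)$. By Cauchy–Schwarz,
$$g_i^2\le\big[(a-\lambda_i)+(\tilde a+\lambda_i)\big]\big[(a-\lambda_i)\omega_i^2+(\tilde a+\lambda_i)\tilde\omega_i^2\big].$$
The first bracket equals $g$. Thus $\square(a+\tilde a)\le|A|^2g-2|\nabla g|^2/g$, a contradiction.

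By (1.2), $1/W=\nu_{d+1}/\varepsilon$ satisfies $\square(1/W)=|A|^2/W$. The same argument without gradient terms gives $\mu^\pm\le C/W\le C/\varepsilon$. ∎

### 3.3 Estimates for the radius

From now on $\tau^8\le\varepsilon\le\tau^4$ and $y=s+\varepsilon$. Then $y\le1$ and $1\le y^{-\eta}\le e^8$.

**Lemma 3.5.** *We have $|\nabla s|\le C\sqrt L$.*

*Proof.* Let $G=|\nabla y|^2+y^2|A|^2$. Bochner's formula and (3.1) give
$$\square|\nabla y|^2=2\nabla y\cdot\nabla\square y-2|\nabla^2y|^2+2|A\nabla y|^2\le4s|A||\nabla A||\nabla y|.$$
By (1.2) and (3.3),
$$\square(y^2|A|^2)\le-2y^2|\nabla A|^2+C|\nabla A||\nabla y|+Cy^{-2}.$$
Young's inequality yields $\square G\le C(1+G)y^{-2}$.

The function $Gy^{-\eta}$ is bounded at $t=0$ and in the wall zone. At a maximum elsewhere, $\nabla G=\eta G\nabla y/y$ and
$$0\le y^{2+\eta}\,\square(Gy^{-\eta})\le C(1+G)-\eta(1-\eta)G|\nabla y|^2.$$
Since $|\nabla y|^2\ge G-C$, this gives $G\le CL$. ∎

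**Lemma 3.6.**

(a) *For a fixed point $o$, $\operatorname{dist}(o,M_t)^2$ decreases at rate at most $C$ while it is at most 1.*

(b) *Let $t\le t'\le t+\tau$, and let $X,\nu,s$ be the values at $(p,t')$, with $s\ge L\delta$. Then some point of $M_t$ has values $X',\nu',s'$ such that, with $o=X'-s'\nu'$,*
$$|X'-X|+|s'\nu'-s\nu|\le C\delta,\qquad|X-o|\le s'+C\delta^2/s.$$

(c) *If $p,q\in M_t$ and $|X(q)-X(p)|\le6\alpha s(p)$, then $s(q)\le(1+C\alpha\sqrt L)s(p)$.*

*Proof.* (a) At a nearest point use $\square|X-o|^2=-2d$, or the bounded speed in the wall zone.

(b) In the wall zone the first bound follows from (3.2) and Lemma 3.2. Elsewhere, mark the values at $(p,t')$ by a subscript 0 and consider $f=|X-X_0|^2+|s\nu-s_0\nu_0|^2$. By (1.2) and (3.1),
$$\square(s\nu)=-2A\nabla s. \tag{3.4}$$
With (3.3) and Lemma 3.5, this gives $\square f\ge-CL$ wherever $f\le L^2\delta^2/4$. Since $\min f=0$ at time $t'$, we get $\min f\le CL\tau$ at time $t$. This proves the first bound.

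By (a) and Proposition 3.4, $|X-X'-s'\nu'|^2\ge s'^2-C\tau$. The parallelogram law then gives $|X-o|^2\le s'^2+C\delta^2$.

(c) By Lemma 3.5, the bound holds on the intrinsic ball of radius $20\alpha s(p)$ about $p$, and $s\ge s(p)/2$ there. By (3.3), this ball contains a graph of slope $O(\alpha)$ over the tangent disc of radius $10\alpha s(p)$. Let $q'$ be the point of this graph with the same projection as $q$. If $q\ne q'$, then $X(q)$ lies in one of the two open balls of Proposition 3.4 at $q'$, which is impossible. ∎

## 4 Heat kernel estimates

Fix a step $\bar\tau\in[\tau^2,\tau]$ and put $\bar\delta=7\sqrt{\bar\tau L}$. Let $\theta\ge\tau$ and $\ell\ge2\theta+\bar\delta$. For a measurable set $E\subset\mathbb R^{d+1}$ and $0<t\le\bar\tau$, set
$$\vartheta=\sqrt{2t},\qquad v(Y,t)=\mathbb P(Y+\vartheta Z\in E).$$
Then $v_t=\Delta v$. Half-spaces maximize $\mathbb E[1_E\,Z\cdot\xi]$ for a given mass, which yields the known fact [4] that
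$$\vartheta\,\Phi^{-1}(v)\text{ is 1-Lipschitz in }Y. \tag{4.1}$$
We also use the tail bound
$$\mathbb E\big[1+|Z|^2;\ \vartheta|Z|\ge\ell\big]\le Ce^{-\ell^2/4\vartheta^2}\le C\tau^5\vartheta\,e^{-\theta^2/\vartheta^2}. \tag{4.2}$$
For the last step, note that $\vartheta^{-1}e^{-\bar\delta^2/4\vartheta^2}$ is largest at $t=\bar\tau$, where it is at most $\tau^5$.

Call $(Y,t)$ *safe* if $v(Y,t)\ge\Phi(\theta/\vartheta)$.

**Lemma 4.1.** *If $E$ contains $\{Y+w:|w|<\ell,\ w\cdot n\le\theta+\tau^2\}$ for a unit vector $n$, then $(Y,t)$ is safe for all $t\le\bar\tau$.*

*Proof.* We have $\Phi((\theta+\tau^2)/\vartheta)-\Phi(\theta/\vartheta)\ge c\tau^2\vartheta^{-1}e^{-\theta^2/\vartheta^2}$. This exceeds the bound in (4.2). ∎

Let $K\subset\mathbb R^{d+1}\times[0,\bar\tau]$ be compact, with $B(Y,\theta)\subset E$ whenever $(Y,0)\in K$. For a unit vector $\xi$, call $(Y,t)\in K$ *slow in direction $\xi$* if the following holds. Whenever a smooth $\psi$ has a local minimum at $(Y,t)$ on $K\cap\{t'\le t\}$, the vector $\nabla\psi$ is a multiple of $\xi$ and
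$$\psi_t\le\Delta\psi-\psi_{\xi\xi}. \tag{4.3}$$
This says that $K$ expands no faster than by mean curvature.

The next lemma is a form of the classical distance function barrier [12, 13]. It is useful when $\theta\ge\delta$.

**Lemma 4.2.** *If every point of $K$ with $t>0$ is safe or slow, then for all such points and all $w$,*
$$v(Y+w,t)\ge\Phi\Big(\frac{\theta-|w|}\vartheta\Big)-\Phi\Big(\frac{-\theta-|w|}\vartheta\Big).$$

*Proof.* Let $g(|w|,t)$ be the right-hand side with some $\theta'<\theta$ in place of $\theta$. It is smooth in $w$, and $g_t=g''$ and $g'<0$ for $|w|>0$.

Suppose that $v(Y+w,t)-g(|w|,t)+\gamma t$ is negative somewhere, with $\gamma>0$. Its lower limit as $t\to0$ or $|w|\to\infty$ is nonnegative, so it has a negative minimum. By (4.1), the point $(Y,t)$ is not safe. Hence (4.3) gives $v_{\xi\xi}\le g_t-\gamma$.

Minimality in $w$ shows that either $w=0$ or $\xi=\pm w/|w|$. In both cases it gives $v_{\xi\xi}\ge g''=g_t$, a contradiction. ∎

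**Lemma 4.3.** *Suppose that every point of $K$ with $t>0$ is either safe, or slow in a direction $\xi$ such that*
$$\{Y+w:|w|<\ell,\ w\cdot\xi\le0\}\subset E. \tag{4.4}$$
*Then $v\ge\Phi((\theta-\tau^3t)/\vartheta)$ on $K\cap\{t>0\}$.*

*Proof.* Take $\theta'\in(\theta/2,\theta)$ and put $\theta(t)=\theta'-\tau^3t$. The function $\psi=v-\Phi(\theta(t)/\vartheta)$ is positive on $K$ for small $t$, because $E$ then contains balls of a fixed radius larger than $\theta'$ about the points of $K$.

Consider a first zero of $\psi$ on $K$. It is not safe. With $\phi=\Phi'(\theta(t)/\vartheta)$, inequality (4.3) gives
$$v_{\xi\xi}\le-\theta(t)\phi/\vartheta^3-\tau^3\phi/\vartheta.$$

Put $\zeta=\vartheta Z\cdot\xi$, so that $v_{\xi\xi}=\vartheta^{-4}\mathbb E[1_E(\zeta^2-\vartheta^2)]$. The half-space $H=\{\zeta\le\theta(t)\}$ has the same Gaussian mass as $E$. For $H$, the same expression equals $-\theta(t)\phi/\vartheta^3$. Therefore
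$$\mathbb E\big[(1_E-1_H)(\zeta^2-\theta(t)^2)\big]\le-\tau^3\vartheta^3\phi.$$

The integrand is nonnegative where $\zeta\ge-\theta(t)$. By (4.4), it vanishes where $\zeta<-\theta(t)$ and $\vartheta|Z|<\ell$. By (4.2), the left-hand side is therefore at least $-C\tau^5\vartheta^3\phi$. This is a contradiction. ∎

## 5 Convergence of the semi-discrete scheme

### 5.1 Time discretization

In case (P) let $\mathcal A_0=\mathcal M$, the unmodified thresholding step.

In case (D) let $\tau_j=4^{-j}\tau$ and $\delta_j=2^{-j}\delta$, and choose $J$ with $\tau^2L^{17}\le\tau_J<4\tau^2L^{17}$. Let $\mathcal M_j$ be the median step of length $\tau_j$, with the Gaussian increment conditioned to have length less than $\delta_j$. For $j=J,\dots,0$ define
$$\mathcal A_jf(x)=\begin{cases}\mathcal M_jf(x),&\rho(x)>4\delta_j,\\ \mathcal A_{j+1}^4f(x),&\rho(x)\le4\delta_j,\ j<J,\\ u_0(x),&\rho(x)\le4\delta_j,\ j=J.\end{cases}$$
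So the step is divided by four whenever the distance to the boundary is halved. The data are frozen in a layer of width $O(\tau L^9)$.

**Problem 5.1.** Starting from $u_0$, compute $u_{k+1}=\mathcal A_0u_k$.

### 5.2 The barrier

Set
$$\sigma_*=\sqrt\tau L^2,\qquad R=\sqrt\tau L^{13/2},\qquad z=y^{1-\eta},\qquad\sigma=\frac{\sigma_*R}{R+z}.$$
Since $y\le z\le e^8y$ and $z\le1$, we have
$$c\tau L^{17/2}\le\sigma\le\sigma_*,\qquad s\sigma\le\tau L^{17/2}. \tag{5.1}$$
With $\hat X=X-\alpha s\nu$, the barrier is
$$S_t=F_t\cup\bigcup_{p\in M_t}\overline B\big(\hat X,\ \alpha s+\sigma-\tau^2t\big).$$

To analyze one step, fix $t$, $\bar\tau$ and a point $p_0$. Let $z_0$ and $\sigma_0$ be the values of $z$ and $\sigma$ at $(p_0,t+\bar\tau)$. Put
$$\kappa=\frac\eta{10},\qquad\theta=\kappa\sigma_0,\qquad\ell=\sigma_0+\bar\delta,\qquad\chi=\frac{z-z_0}{R+z_0}.$$
We replace $\sigma=\sigma_0/(1+\chi)$ by its tangent $\tilde\sigma=\sigma_0(1-\chi)\le\sigma$, and consider the balls
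$$B_p=\overline B(\hat X,b),\qquad b=\alpha s+\beta,\qquad\beta=\tilde\sigma-\theta-\tau^2t.$$
Here $t$ is fixed, so $\beta$ is a decreasing function of $y$ alone.

We use these balls at times $t'\in[t,t+\bar\tau]$, for $(p,t')$ in a *window*:

- If $z_0\ge R$, the window is $\{|\chi|\le\kappa\}$ and is called *fine*.
- If $z_0<R$, it is $\{\chi\le\kappa\}$ and is called *coarse*.

The *ends* are the points of equality. There
$$\sigma-\tilde\sigma=\frac{\sigma_0\chi^2}{1+\chi}\ge\tfrac12\kappa^2\sigma_0. \tag{5.2}$$
We have $y|\beta'|=(1-\eta)\sigma_0z/(R+z_0)$ and $\tau^2t\le\tau\le\theta$. Hence, throughout the window,
$$\begin{gathered}(1-3\kappa)\sigma_0\le\beta\le\sigma\le2\sigma_0,\qquad y|\beta'|\le(1-\tfrac\eta2)\beta,\\ |\beta'|\le CL^{-9/2},\qquad\beta''=\eta|\beta'|/y.\end{gathered} \tag{5.3}$$
In a coarse window we also have $|\beta'|\ge cL^{-9/2}$ and $\theta\ge\delta$, and the window misses the wall zone.

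Call a point of the window *regular* if $z\ge\kappa R$. All ends, and all points of fine windows, are regular. At regular points $s\ge cR/L$ and $s\sigma_0\ge c\sigma_*R/L$. Therefore
$$\sigma_0+\delta\ll\alpha s,\qquad(\sigma_0+\delta)^2/s\le CL^{-7/2}\sigma_0. \tag{5.4}$$

### 5.3 Consistency

**Lemma 5.2.** *Let $(p,t')$ be regular and $Y\in B_p$. Take $o$ from Lemma 3.6(b), and put $n=(Y-o)/|Y-o|$. Then*
$$\{Y+w:\ |w|<\ell,\ w\cdot n\le\theta+\sigma-\tilde\sigma-CL^{-5/2}\sigma_0\}\subset S_t. \tag{5.5}$$
*If $(Y-\hat X)\cdot\nu\le0$, then $B(Y,\ell)\subset S_t$.*

*Proof.* Since $|X-o-s\nu|\le C\delta$, we have $(X-o)\cdot\nu\ge|X-o|-C\delta^2/s$. Hence $|\hat X-o|\le s'-\alpha s+C\delta^2/s$. For $|w|<\ell$, this gives
$$|Y+w-o|\le s'+\beta+w\cdot n+C(\delta^2+\ell^2)/s.$$

Now $B(o,s')\subset F_t$. So, by (5.4), a point $Y+w$ of the set in (5.5) lies within distance $(1-C'L^{-5/2})\sigma-\tau^2t$ of $F_t$. Here $C'$ is as large as we wish if the constant in (5.5) is large.

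Suppose that this point is not in $F_t$, and let $q$ be a nearest point of $M_t$. Then $|X(q)-X'|\le6\alpha s'$, so Lemma 3.6(c) gives $s(q)\le(1+CL^{-5/2})s$. Thus $\sigma(q)\ge(1-CL^{-5/2})\sigma$. The point therefore lies in $\overline B(X(q),\sigma(q)-\tau^2t)\subset S_t$.

If $(Y-\hat X)\cdot\nu\le0$, then
$$|Y-X+s\nu|^2\le(1-\alpha)^2s^2+b^2\le(1-\alpha/2)^2s^2.$$
By (5.4), it follows that $B(Y,\ell)\subset B(o,s')$. ∎

**Lemma 5.3.** *Let $(p,t')$ lie in the window, not at an end, with $t'>t$. Suppose that $Y=\hat X+b\xi$, with $|\xi|=1$, is not interior to any ball $B_q$ with $q$ near $p$.*

(a) *If $\xi\cdot\nu>0$, then $s|\xi-\nu|\le C\sqrt L\,\sigma_0$ and $|Y-X|\le3\sigma_0$.*

(b) *Suppose that $X\in\Omega\times\mathbb R$, and that either $\xi\cdot\nu>0$ or the window is coarse. Then the union of the balls of the window is slow at $(Y,t')$ in direction $\xi$.*

*Proof.* Put $\gamma=\xi\cdot\nu$ and $\xi_i=\xi\cdot e_i$. We have
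$$\nabla_i\hat X=(1-\alpha s\lambda_i)e_i-\alpha s_i\nu,\qquad b_i=(\alpha-|\beta'|)s_i.$$
The function $q\mapsto|Y-\hat X(q)|-b(q)$ has a local minimum at $p$. Hence $\xi\cdot\nabla_i\hat X+b_i=0$, that is,
$$(1-\alpha s\lambda_i)\xi_i=Ns_i,\qquad N=|\beta'|-\alpha(1-\gamma). \tag{5.6}$$

(a) If $\gamma>0$, then $1-\gamma\le|\xi^\top|^2$. Since $\alpha\sqrt L\ll1$, (5.6) and Lemma 3.5 give $|\xi^\top|\le C\sqrt L|\beta'|$, and then $|N|\le|\beta'|$. Now use (5.3) and $Y-X=\alpha s(\xi-\nu)+\beta\xi$.

(b) The vectors $g_i=\nabla_i\hat X+b_i\xi$ are orthogonal to $\xi$. Their Gram matrix is
$$G=\Lambda^2+m\,\nabla s\otimes\nabla s,\qquad\Lambda=I-\alpha sA,\qquad m=|\beta'|(2\alpha-|\beta'|)\ge0.$$
It satisfies $\|G\|^{1/2}\le1+2\alpha$. The vectors $f_i=\sum_j(G^{-1/2})_{ij}g_j$ form an orthonormal basis of $\xi^\perp$.

By concavity of the trace of the square root,
$$\operatorname{tr}G^{1/2}\ge\operatorname{tr}\Lambda+\tfrac12m|\nabla s|^2\|G\|^{-1/2}.$$
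Therefore
$$\sum_i|f_i-g_i|^2=\operatorname{tr}(G^{1/2}-I)^2\le\alpha^2s^2|A|^2+4\alpha^2|\beta'||\nabla s|^2. \tag{5.7}$$

Extend $\xi$ to a unit field with $b\nabla_i\xi=f_i-g_i$ at $p$, and set $\tilde Y=\hat X+b\xi$. Then $\nabla_i\tilde Y=f_i$ at $p$.

Let $\psi$ be a test function as in (4.3). Minimality on $B_p$ gives $\nabla\psi=-|\nabla\psi|\xi$. Minimality along $\tilde Y$ gives $\square[\psi(\tilde Y,\cdot)]\le0$, which reads
$$\psi_t-\Delta\psi+\psi_{\xi\xi}\le|\nabla\psi|\,Q,\qquad Q=\xi\cdot\square\hat X+\square b+\frac1b\sum_i|f_i-g_i|^2.$$
It remains to show that $Q\le0$.

By (3.4), (5.6) and (3.3),
$$\xi\cdot\square\hat X=2\alpha\sum_i\lambda_is_i\xi_i\le C\alpha|N||\nabla s|^2/y.$$
By (3.1),
$$\square b=-(\alpha-|\beta'|)s|A|^2-\beta''|\nabla s|^2.$$
Using (5.7) and $b\ge\alpha y$, we obtain
$$Q\le-\Big(\frac{\alpha\beta}b-|\beta'|\Big)s|A|^2-\big((\eta-4\alpha)|\beta'|-C\alpha|N|\big)\frac{|\nabla s|^2}y.$$

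The first bracket is nonnegative because, by (5.3),
$$\frac{b|\beta'|}{\alpha\beta}=\frac{s|\beta'|}\beta+\frac{|\beta'|}\alpha\le1-\frac\eta2+CL^{-3/2}\le1.$$
The second bracket is nonnegative if $\gamma>0$, since then $|N|\le|\beta'|$. In a coarse window it is nonnegative for every $\gamma$, since $\alpha|N|\le CL^{-6}\ll\eta|\beta'|$. ∎

### 5.4 Stability

**Proposition 5.4.** *Let $\tau^2L^{17}\le\bar\tau\le\tau$ and $t+\bar\tau\le T$. If $Y_0\in S_{t+\bar\tau}$ and $\rho(Y_0)>4\bar\delta$, then, with $\vartheta=\sqrt{2\bar\tau}$,*
$$\mathbb P\big(Y_0+\vartheta Z\in S_t,\ \vartheta|Z|<\bar\delta\big)>\tfrac12.$$

*Proof.* We use repeatedly that, at every point of the surface, either $\sigma\ge\sigma_*/2$ or $\alpha s\ge\sigma_*$. The first holds if $z\le R$ and the second if $z>R$.

*Step 1: interior points.* Suppose that $Y_0\in F_{t+\bar\tau}$ has distance at least $\sigma_*/4$ from $M_{t+\bar\tau}$. It suffices to show $B(Y_0,\delta)\subset S_t$.

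Otherwise take $Y\in B(Y_0,\delta)\setminus S_t$, with nearest point $q\in M_t$. Since $|Y-X(q)|>\sigma(q)-\tau$, either $|Y-X(q)|\ge\delta$ or $s(q)\ge\delta$. In both cases some open ball of radius $\delta$, centred within $2\delta$ of $Y_0$, misses $F_t$. By Lemma 3.6(a), its centre is not in $F_{t+\bar\tau}$. This contradicts $\delta\ll\sigma_*$.

*Step 2: the remaining points.* Every other point of $S_{t+\bar\tau}$ lies in the ball of some $p_0$, because these balls reach depth $2\alpha s+\sigma-\tau^2(t+\bar\tau)\ge\sigma_*/4$. Take the window of $p_0$, and set
$$E=S_t\cup\{|Y-Y_0|\ge\bar\delta\}.$$
Let $K$ be the union of the balls of the window, intersected with $\overline B(Y_0,\bar\delta+2\ell)$, with time counted from $t$. Since $\tilde\sigma\le\sigma$, the initial condition of Section 4 holds.

Take $(Y,t')\in K$ with $t'>t$, and let $Y\in B_p$. By Lemma 4.1, this point is safe in each of the following situations:

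- $|Y-Y_0|\ge\bar\delta+\ell$.
- $(p,t')$ is an end. Here we use (5.2) and (5.5).
- The window is fine and $(Y-\hat X)\cdot\nu\le0$. Here we use the last part of Lemma 5.2.

Suppose that none of these holds for any ball of the window containing $Y$.

If $Y$ is interior to such a ball, then it stays in that ball at nearby times. Every test function then has $\nabla\psi=0$, $D^2\psi\ge0$ and $\psi_t\le0$. So the point is slow in every direction. In a fine window, (5.5) gives (4.4) for $\xi=n$.

Otherwise Lemma 5.3 applies, once we check that $X\in\Omega\times\mathbb R$. This is only in question in the wall zone. There the window is fine, and (3.2) and (5.1) give $\sigma_0\le C\tau L^{17/2}\ll\bar\delta$. By Lemma 5.3(a),
$$|X-Y_0|\le3\sigma_0+\bar\delta+\ell<4\bar\delta,$$
as required. So the point is slow in direction $\xi$.

In a fine window we must still verify (4.4). The identity
$$Y-o=(X-s\nu-o)+(1-\alpha)s\nu+b\xi$$
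and Lemma 5.3(a) give $|n-\xi|\le C\sqrt L(\sigma_0+\delta)/s$. If $|w|<\ell$ and $w\cdot\xi\le0$, then (5.4) yields $w\cdot n\le CL^{-3}\sigma_0\ll\theta$. Thus (5.5) implies (4.4).

*Step 3: conclusion.* At the final time, $Y_0$ lies within distance $\theta-\tau^2\bar\tau$ of $K$, and $\tau^2\bar\tau\ge\tau^4$. For a coarse window, apply Lemma 4.2 and use $\theta\ge\delta$. For a fine window, apply Lemma 4.3 and (4.1). In both cases
$$v(Y_0,\bar\tau)\ge\Phi\big(\tau^4/(2\vartheta)\big)-\tau^{12}\ge\tfrac12+\tau^4.$$
Since $\mathbb P(\vartheta|Z|\ge\bar\delta)\le C\tau^6$, the assertion follows. ∎

### 5.5 Convergence

**Theorem 5.5.** *Let $u$ solve Problem 2.1 and let $u_k$ solve Problem 5.1. There are $\tau_0,C>0$ such that*
$$\|u_k-u(\cdot,k\tau)\|_{L^\infty(\Omega)}\le C\tau|\log\tau|^9\qquad\text{for }\tau\le\tau_0,\ k\tau\le T.$$
*In case (P) the constants depend only on $d$, and $T=1/\tau$ is allowed. In case (D) they depend on $\Omega$, $u_0$ and $T$.*

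*Proof.* Put $e(t)=C_1\tau L^9+\tau^2t$, with $C_1$ a large constant. Say that $f$ satisfies $(I_t)$ if
$$\varepsilon x_{d+1}\le f(x)+e(t)\qquad\text{on }S_t\cap(\Omega\times\mathbb R).$$

*Boundary values.* Consider a ball of $S_t$ whose base point lies in the wall zone. By (3.2) and (5.1), it lies within $C\tau L^{17/2}$ of $F_t$. By Lemma 3.2 and (2.1), its points over $\Omega$ satisfy $\varepsilon x_{d+1}\le u^\varepsilon(x,t)+C\tau L^{17/2}$. Only such balls reach the frozen layer, where $|u^\varepsilon-u_0|\le C\tau L^9$. Hence $u_0$ satisfies the inequality in $(I_t)$ on that layer, for all $t\le T$.

*Initial values.* At $t=0$, the function $U=u_0(x)-\varepsilon x_{d+1}$ has bounded Hessian, and $|\nabla U(X)|=W=s/c_0$. Outside the wall zone, $U\ge0$ on $B(\hat X,\alpha s)$. So, by (5.1), $U\ge-C\sigma(s+\sigma)\ge-C\tau L^{17/2}$ on the corresponding ball of $S_0$. Together with the previous paragraph, this shows that $u_0$ satisfies $(I_0)$.

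*One step.* Suppose that $f$ satisfies $(I_t)$. Let $(x,x_{d+1})\in S_{t+\tau_j}$ with $\rho(x)>4\delta_j$; in case (P) take $j=0$. By Proposition 5.4, with probability greater than $\frac12$ the Gaussian increment is shorter than $\delta_j$ and $f$ at the displaced point is at least $\varepsilon x_{d+1}-\varepsilon-e(t)$. Since $\varepsilon\le\tau^2\tau_j$, every median, conditioned or not, is at least $\varepsilon x_{d+1}-e(t+\tau_j)$.

By downward induction on $j$, the function $\mathcal A_jf$ satisfies $(I_{t+\tau_j})$. Hence $u_k$ satisfies $(I_{k\tau})$. Evaluating on $M_{k\tau}$ gives $u^\varepsilon(\cdot,k\tau)\le u_k+C\tau L^9$.

The argument works for any choice of median. It therefore applies to $-u_0$ and $-u_k$, after reflecting $x_d$ in case (D). We conclude that
$$\|u_k-u^\varepsilon(\cdot,k\tau)\|_{L^\infty}\le C\tau L^9\qquad\text{for all }\varepsilon\in[\tau^8,\tau^4]. \tag{5.8}$$

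*Removing the regularization.* Apply (5.8) at both ends of this range and use $|u_t^\varepsilon|\le C$. This gives $\|u^{\tau^4}-u^{\tau^8}\|_{L^\infty}\le C\tau|\log\tau|^9$ on $[0,T]$. Replace $\tau$ by $\tau^{2^i}$ and sum over $i\ge0$. Since $u^\varepsilon\to u$, we get $\|u^{\tau^4}-u\|_{L^\infty}\le C\tau L^9$. Together with (5.8), this proves the theorem. ∎

Let $E^\lambda(t)=\{u(\cdot,t)\ge\lambda\}$ and $E^\lambda_k=\{u_k\ge\lambda\}$. The sets $E^\lambda_k$ are computed from $E^\lambda(0)$ alone.

**Corollary 5.6.** *Let $e=C\tau|\log\tau|^9$.*

(a) *For every $\lambda$, we have $E^{\lambda+e}(k\tau)\subset E^\lambda_k\subset E^{\lambda-e}(k\tau)$.*

(b) *Fix $T$. For almost every $\lambda$ there is $C_\lambda$, independent of $\tau$, such that*
$$\int_0^T\big|E^\lambda_{\lfloor t/\tau\rfloor}\,\triangle\,E^\lambda(t)\big|\,dt\le C_\lambda\,\tau|\log\tau|^9.$$
*In case (P) the volume is taken in one period cell.*

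(c) *In case (P), suppose that $u_0$ is smooth, that 0 is a regular value, and that $\partial E^0(0)$ has positive mean curvature. Then, for some $C'$ depending on $u_0$,*
$$E^0(k\tau+C'e)\subset E^0_k\subset E^0(k\tau-C'e)\qquad\text{whenever }k\tau\ge C'e.$$

*Proof.* Part (a) restates the theorem.

For (b), the bound $|u_t|\le C$ shows that the symmetric difference lies in $\{|u-\lambda|\le2e\}$. The space-time distribution function of $u$ is monotone, hence differentiable at almost every $\lambda$.

For (c), the level sets near 0 initially move inward with speed bounded below. Hence $E^0(C'e)\subset E^e(0)$ and $E^{-e}(C'e)\subset E^0(0)$. Now use the comparison principle and (a). ∎

## 6 Implementation and examples

No computations are reported here, and the exponent 9 has not been optimized.

### 6.1 Work and spatial discretization

In case (D), one application of $\mathcal A_0$ uses $4^j$ steps of level $j\ge1$. Each is needed only in a strip of width $O(\delta_j)$. The total volume treated per period is $O(2^J\delta)=O(L^{-8})$, which is less than that of the single step in the bulk.

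In case (P), one may threshold at the centres of the cells of a grid of size $h$. The map $\mathcal M$ is a contraction and preserves Lipschitz constants. So this adds at most $Ckh$ to the error after $k\ge1$ steps, and the choice $h\le\tau^2$ retains (1.1) on bounded time intervals.

### 6.2 Examples

**Example 1 (sharpness).** In case (P), let $u_0=-|x|^2/2$ near 0, and let this be its only global maximum in the period cell. Then
$$u(0,\tau)=-(d-1)\tau,\qquad u_1(0)=-m_d\tau+o(\tau),$$
where $m_d>d-1$ is the median of $|Z|^2$. For instance, $m_2=2\log2$. So order one cannot be improved.

With $u_0=-|x|$ near 0, the same computation gives an error of order $\sqrt\tau$. Some regularity of the data beyond Lipschitz continuity is therefore necessary, although none is needed of the solution.

**Example 2 (a frame with corners).** Let $\Gamma\subset\mathbb R^3$ be a planar rectangle. Suppose that $u_0$ is as in (P) and changes sign under the half-turn about each edge of $\Gamma$. The flow and $\mathcal M$ preserve these symmetries, so $u$ and all $u_k$ vanish on $\Gamma$. This imposes the Dirichlet condition by Schwarz reflection. Theorem 5.5 then applies to the unmodified scheme up to time $1/\tau$, despite the corners.
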